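\documentclass[a4paper]{article}
\usepackage[margin=22truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb,tikz-cd}
\usepackage[shortlabels]{enumitem}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\MTM}{\mathsf{MTM}(\mathbb{Z})}
\newcommand{\DM}{\mathsf{DM}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{deflem}[theorem]{Definition-Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
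\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{\bfseries Drinfeld Associators and the Motives\\ of Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For $g\geq 2$, the relative completion of a genus $g$ mapping class group, based at a maximally degenerate curve, is shown to be a mixed Tate motive over $\Z$. It follows that the Johnson homomorphism is motivic in all weights. This solves a problem of Hain. The proof uses the Knizhnik--Zamolodchikov associator to control the fibre of the map forgetting a framed point, and then recovers the whole group from its action on that fibre. In genus $1$, where the relative completion is not of Tate type, we realise its coordinate ring by a Voevodsky motive in a different way.
\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification: 14C15, 14D07, 14H10, 57K20.}

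\section{Introduction}

The \textit{relative completion} $G$ of a mapping class group $\Gamma$ is a pro-algebraic group, an extension of the symplectic group by a pro-unipotent group. Hain \cite{hain97,hain98} equipped it with a mixed Hodge structure, which depends on a base point in the moduli space of curves. In genus $0$, it is the unipotent completion of a braid group. For a tangential base point, its Hodge structure then comes from a \textit{mixed Tate motive} over $\Z$ by the work of Deligne and Goncharov \cite{dg}, and its periods are governed by the Knizhnik--Zamolodchikov (KZ) associator of Drinfeld \cite{drinfeld}.

In the introduction of his survey \cite{hain20}, Hain poses the following problem. For each $g$ and a suitable base point, construct a Voevodsky motive whose Hodge realisation is the coordinate ring $\cO(G)$, and deduce that the Johnson homomorphism is motivic.

Earlier work comes close to this in two ways. First, Jacobsen \cite{jacobsen} endows relative completions with the structure of Nori motives. This yields neither a Voevodsky motive nor an object of $\MTM$, the category of mixed Tate motives over $\Z$. Second, the fundamental group of a maximally degenerate curve is assembled from copies of $\mathbb{P}^1\setminus\{0,1,\infty\}$; see Ihara--Nakamura \cite{in} for the Galois action, and \cite{hain20,ichikawa} for the Hodge structure. This only gives access to the quotient of $G$ which acts on the surface group. Whether that quotient is all of $G$ is the injectivity problem for the Johnson homomorphism. Naef and Willwacher \cite[Corollary 7]{nw} prove injectivity in weight $W$ for $g\geq 3W\geq 6$, which covers finitely many weights in each genus.\\

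In this paper, we treat all weights at once and make no use of injectivity. Let $\Sigma$ be a surface of genus $g$ with any number of punctures and boundary components. An \textit{Ihara point} of its moduli space is a tangential base point at a maximally degenerate curve, normalised as in Definition \ref{def:ihara}. Two such points $v,v'$ determine a torsor $G_{v,v'}$ of paths, and $G_{v,v}$ is the relative completion based at $v$.

\begin{theorem*}[Theorem \ref{thm:main}]
For $g\geq 2$ and any Ihara points $v,v'$, the limit mixed Hodge structure on $\cO(G_{v,v'})$ is the realisation of an ind-object of $\MTM$. This object is unique, and the composition of paths is a morphism of motives.
\end{theorem*}

\begin{theorem*}[Theorem \ref{thm:johnson}]
For $g\geq 2$, the Johnson homomorphism at an Ihara point is a morphism of pro-objects of $\MTM$.
\end{theorem*}

\noindent In terms of the Tannaka group $\mathbf{M}$ of mixed Hodge structures, the first theorem provides the dashed arrow in the diagram below.
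\[\begin{tikzcd}[cramped]
\mathbf{M}\arrow[r,two heads]\arrow[rd,"\text{Hodge structure}"'] & \pi_1(\MTM)\arrow[d,dashed]\\
& \Aut(G_{v,v})
\end{tikzcd}\]
As a consequence, all periods of these groups are multiple zeta values, up to powers of $2\pi i$. Together with the recently proved Deligne--Drinfeld conjecture \cite{openai}, it also follows that the pro-algebraic Grothendieck--Teichm\"uller group acts on them (Corollary \ref{cor:gt}). For actions on profinite mapping class groups, see \cite{hls,ns,br}.\\

Our method shares an ingredient with the work of Taniguchi \cite{tan} and, in genus $0$, Massuyeau \cite{mas}. They restrict an associator to the fibre of the map that forgets one framed strand. This fibre is the fundamental group of the unit tangent bundle of a surface, and the restriction describes the loop operations on it. We start from the same kind of fibre and then travel back from the fibre to the mapping class group. Let $K$ be the kernel of the horizontal arrow above. Since the KZ associator is motivic, $K$ fixes the framed fibre. An element of $K$ can therefore alter a mapping class supported on a handle only by something that commutes with the fibre. A second handle forces this error to be central, and a central error is a character, which is seen to vanish on one Dehn twist.

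The passage between pants decompositions by four-holed spheres was used by Hain \cite{hain08} to compare weight filtrations. Detecting mapping classes through their action on a point-pushing subgroup is in the spirit of Asada's work \cite{asada} on the congruence subgroup problem.

In genus $1$ the first theorem is false, because of cusp forms. There we prove the following weaker statement, which settles the existence part of Hain's problem in the remaining genus.

\begin{theorem*}[Theorem \ref{thm:genusone}]
For any $x\in\cM_{1,1}(\C)$, the mixed Hodge structure on $\cO(G_{x,x})$ is the realisation of a Voevodsky motive over $\C$.
\end{theorem*}

\noindent We make no claim about the Johnson homomorphism in genus $1$, or about $\ell$-adic realisations.\\

\noindent\textbf{Organisation of the paper.} Sections \ref{sec:rel} and \ref{sec:tate} collect what we need on limit mixed Hodge structures and mixed Tate motives. The framed fibre is studied in Section \ref{sec:fibre}, and the first theorem is proved in Section \ref{sec:main}. Section \ref{sec:johnson} contains the consequences, and Section \ref{sec:one} deals with genus $1$. A topological lemma is proved in Section \ref{sec:proof}.\\

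\noindent\textbf{Conventions.} Mixed Hodge structures and their variations are rational and graded-polarisable, and motives have rational coefficients. Surfaces are connected and oriented. A curve on a surface is simple, closed and taken up to isotopy, and $T_c$ is the Dehn twist along $c$. Two curves are called disjoint if they have disjoint representatives, so they may coincide.

\section{Relative Completions and Ihara Points}\label{sec:rel}

Let $\Sigma$ be a surface of genus $g$ with $n$ punctures and $r$ boundary components, of negative Euler characteristic. We write $\cM_\Sigma$ for the moduli stack of smooth complex curves of genus $g$ with $n+r$ labelled points and a non-zero tangent vector at each of the last $r$. Its fundamental group is the pure mapping class group $\Gamma=\Gamma_\Sigma$. Let $H$ be the first rational homology of the closed surface of genus $g$.

\begin{definition}
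A finite-dimensional rational representation of $\Gamma$ is \textit{of symplectic type} if it has a $\Gamma$-stable filtration whose graded quotients come from algebraic representations of $\mathrm{Sp}(H)$. The \textit{relative completion} $G$ is the Tannaka group of the category of such representations. For $x,y\in\cM_\Sigma$, we denote by $G_{x,y}$ the scheme of isomorphisms between the fibre functors at $x$ and $y$. An admissible variation of mixed Hodge structure on $\cM_\Sigma$ is \textit{of symplectic type} if its monodromy is.
\end{definition}

The topological paths from $x$ to $y$ are Zariski dense in $G_{x,y}$. For $g=0$, being of symplectic type means being unipotent.

\begin{theorem}[Hain \cite{hain98,hain17,hain20}]\label{thm:hain}
The rings $\cO(G_{x,y})$ are the fibres of a filtered union of admissible variations on $\cM_\Sigma\times\cM_\Sigma$. Their products and units, and the maps dual to the groupoid operations, are morphisms of variations. For each variation $\V$ of symplectic type, so is the map of matrix coefficients
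\[
\mu\colon V_y^*\otimes V_x\to\cO(G_{x,y}),\qquad \xi\otimes u\mapsto\big(\gamma\mapsto\xi(\gamma u)\big).
\]
\end{theorem}

\noindent The images of the maps $\mu$ exhaust $\cO(G_{x,y})$. Indeed, for a fixed $x_0$, the rings $\cO(G_{x_0,y})$ form a union of variations of symplectic type in $y$, with the regular representation as monodromy. All these statements pass to limit mixed Hodge structures at tangential base points.\\

Next, we specify the base points. A \textit{standard coordinate} at one of the points $0,1,\infty\in\mathbb{P}^1$ is a M\"obius transformation which permutes these three points and sends the given one to $0$. There are two at each point, and their derivatives differ by a sign.

\begin{definition}\label{def:ihara}
A pants decomposition $\cP$ of $\Sigma$ determines a stable curve whose components are copies of $(\mathbb{P}^1;0,1,\infty)$. Choose a standard coordinate at each special point of each component. Smoothing the node of $c\in\cP$ by $tt'=q_c$ gives coordinates $(q_c)_{c\in\cP}$ on the deformation space. The tangential base point $\sum_c\partial/\partial q_c$, together with the vectors $\partial/\partial t$ at the last $r$ labelled points, is called an \textit{Ihara point} of $\cM_\Sigma$. A \textit{marking} of it is a choice of the branches $\log q_c$ and a compatible lift to the part of the universal cover where the curves of $\cP$ are short.
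\end{definition}

Let $\V$ be a variation of symplectic type, and $V$ the space of its flat sections on the universal cover. Each $T_c$ acts unipotently on $V$, and we put $N_c=\log T_c$. A marked Ihara point over $\cP$ puts a limit mixed Hodge structure on the vector space $V$. We use the following standard properties of such limits; see \cite{kashiwara,saito}, and \cite{hain08} for the case of moduli spaces.
\begin{enumerate}[(L1)]
\item If $c$ is a curve of $\cP$ or a boundary component of $\Sigma$, then $N_c\colon V\to V(-1)$ is a morphism. Changing the standard coordinates or the marking transports the limit by an operator $\exp\big(\frac12\sum_c m_cN_c\big)$ with $m_c\in\Z$, the sum running over these curves.
\item An element $f\in\Gamma$ carries the limit at a marked Ihara point over $\cP$ to the limit at the translated point over $f\cP$.
\item Limits can be taken in stages. Let $c\in\cP$, cut $\Sigma$ along the other curves of $\cP$, and let $Y$ be the piece containing $c$. Then the specialisation of $\V$ along those other curves is an admissible variation $\V_Y$ on $\cM_Y$, with monodromy $\Gamma_Y\to\Gamma\to\mathrm{GL}(V)$. Its limit at a marked Ihara point of $\cM_Y$ is the limit of $\V$ at the corresponding marked Ihara point of $\cM_\Sigma$.
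\end{enumerate}
In (L3), the piece $Y$ is a four-holed sphere or a one-holed torus, where a hole may be a puncture. We also need the normality theorem in the following form.

\begin{theorem}[Andr\'e \cite{andre}]\label{thm:andre}
For an admissible variation $\V$, the Lie algebra of the Zariski closure of the monodromy group underlies a sub-variation of $\End(\V)$.
\end{theorem}

\section{Mixed Tate Motives and the Group $K$}\label{sec:tate}

The Tannakian category $\MTM$ is a full subcategory of Voevodsky's category of motives over $\Q$. A mixed Hodge structure is called \textit{motivic} if it is the Hodge realisation of an object of $\MTM$, and we use the same word for ind- and pro-objects. Put $U=\mathbb{P}^1\setminus\{0,1,\infty\}$.

\begin{theorem}[Deligne--Goncharov \cite{dg}]\label{thm:dg}\
\begin{enumerate}[(1)]
\item The Hodge realisation of $\MTM$ is fully faithful, and its essential image is closed under subquotients.
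\item The unipotent path torsors of $U$ between the tangent vectors given by standard coordinates are motivic.
\end{enumerate}
\end{theorem}

\noindent The Hodge structure in (2) is the one encoded by the KZ associator, which is the regularised holonomy of the straight path from $0$ to $1$.

Let $\mathbf{M}$ be the Tannaka group of mixed Hodge structures, with respect to the underlying rational vector space. By (1), the homomorphism $\mathbf{M}\to\pi_1(\MTM)$ is faithfully flat. Let $K$ be its kernel. Then a mixed Hodge structure is motivic if and only if $K$ acts trivially on it. Since $K$ is reduced, this can be tested on points with values in fields.

From now on, we fix a field $\K\supset\Q$, an element $\kappa\in K(\K)$ and a variation $\V$ of symplectic type on $\cM_\Sigma$. Scalars are extended to $\K$ without change of notation.

\begin{deflem}\label{def:rho}
For a pants decomposition $\cP$, let $\rho_\cP\in\mathrm{GL}(V)$ be the action of $\kappa$ on the limit of $\V$ at a marked Ihara point over $\cP$. It depends only on $\cP$, and for $f\in\Gamma$ we have
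\begin{equation}\label{eq:equiv}
\rho_{f\cP}=f\rho_\cP f^{-1}.
\end{equation}
\end{deflem}
\noindent Proof. The group $K$ acts trivially on $\Q(1)$. Hence $\kappa$ commutes with the operators $N_c$ of (L1), and so is unchanged when it is conjugated by $\exp\big(\frac12\sum m_cN_c\big)$. The formula follows from (L2). \qed\\

For a one-holed torus $E\subset\Sigma$, let $\Gamma_E\subset\Gamma$ be the subgroup of classes supported on $E$, and $\overline{\Gamma}_E$ the Zariski closure of its image in $\mathrm{GL}(V)$.

\begin{lemma}\label{lem:normal}
Suppose that $g\geq2$ and that $\cP$ contains $\partial E$. Then $\rho_\cP$ normalises $\overline{\Gamma}_E$.
\end{lemma}
\noindent Proof. Apply (L3) to the curve of $\cP$ inside $E$, so that $Y=E$. By Theorem \ref{thm:andre} for $\V_E$, the Lie algebra of $\overline{\Gamma}_E$ is a sub-Hodge structure of the limit of $\End(\V)$ over $\cP$. It is therefore stable under conjugation by $\rho_\cP$. The group $\overline{\Gamma}_E$ is connected, since $\Gamma_E$ is generated by Dehn twists and these act unipotently. \qed

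\section{Restriction to the Framed Fibre}\label{sec:fibre}

Two pants decompositions are related by an \textit{A-move} if they differ in one curve inside a four-holed sphere, the old and the new curve meeting twice. The next lemma is where the associator enters.

\begin{lemma}\label{lem:amove}
If $\cP$ and $\cP'$ are related by an A-move, then $\rho_\cP=\rho_{\cP'}$.
\end{lemma}
\noindent Proof. Let $Y$ be the four-holed sphere. The curves in $Y$ span an isotropic subspace $I\subset H$, and the twists along them act trivially on $I$ and on $H/I$. Hence $\Gamma_Y$ acts unipotently on $H$, and therefore on $V$. In other words, the variation $\V_Y$ of (L3) is of symplectic type on $\cM_Y$. Let $w,w'$ be marked Ihara points of $\cM_Y$ over the restrictions of $\cP$ and $\cP'$, and $G^Y_{w,w'}$ the unipotent torsor of paths between them.

We claim that $\cO(G^Y_{w,w'})$ is motivic. Place the four points at $0,1,\infty,\lambda$, and use the coordinates $t$, $t-1$, $1/t$, $t-\lambda$ to measure tangent vectors. This identifies $\cM_Y$ with $U\times\mathbb{G}_m^j$, where $j\leq4$ is the number of boundary components of $Y$. An Ihara point lies over a standard tangent vector of $U$. Each of its other coordinates has the form $\pm s^m$, to leading order in a standard coordinate $s$ at that cusp of $U$. Thus $\cO(G^Y_{w,w'})$ is the tensor product of the ring in Theorem \ref{thm:dg} (2) and of $j$ rings coming from $\mathbb{G}_m$. The regularised logarithms defining the latter lie in $\pi i\Z$, so these rings are direct sums of Tate structures. This shows the claim.

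By Theorem \ref{thm:hain} for $Y$, the map $\mu\colon V_{w'}^*\otimes V_w\to\cO(G^Y_{w,w'})$ commutes with $\kappa$, which acts trivially on the target. The markings determine a path from $w$ to $w'$ whose parallel transport is the identity of $V$. Evaluating at this path, we obtain
\[
\xi\big(\rho_{\cP'}^{-1}\rho_\cP\,u\big)=\xi(u)\qquad(\xi\in V^*,\ u\in V),
\]
as required. \qed\\

A \textit{cut system} is a set $\ba=\{a_1,\dots,a_g\}$ of disjoint curves whose complement is connected and planar. Every pants decomposition contains one: take the curves outside a spanning tree of the dual graph.

\begin{lemma}\label{lem:cut}
The operator $\rho_\cP$ is the same for all $\cP$ containing a given cut system $\ba$. Denote it by $\rho_\ba$. If $f\in\Gamma$ and the curves of $f\ba$ are disjoint from those of $\ba$, then $f$ commutes with $\rho_\ba$.
\end{lemma}
\noindent Proof. Any two pants decompositions of a planar surface are connected by A-moves \cite{ht,hls}. Applying this to the complement of $\ba$, we get the first assertion from Lemma \ref{lem:amove}. For the second, choose $\cP$ containing $\ba\cup f\ba$. Then $\rho_\ba=\rho_\cP=\rho_{f\ba}$, and $\rho_{f\ba}=f\rho_\ba f^{-1}$ by \eqref{eq:equiv}. \qed\\

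Now assume $g\geq2$. Fix a cut system $\ba$ and a curve $b$ which meets $a_1$ once and is disjoint from $a_2,\dots,a_g$. Let $E$ be a regular neighbourhood of $a_1\cup b$, so that $\Gamma_E$ is generated by $T_{a_1}$ and $T_b$. We regard one side of $a_2$ as a framed point and let it travel around $E$. This produces a homomorphism from the fundamental group of the unit tangent bundle of $E$ to $\Gamma$, whose image $P$ we call the \textit{framed fibre}.

\begin{lemma}\label{lem:top}
There are curves $a'$, $b'$ and $e$ on $\Sigma$ with the following properties.
\begin{enumerate}[(1)]
\item The group $P$ is normalised by $\Gamma_E$, and is generated by $T_{a_2}$, $T_{a_1}T_{a'}^{-1}$ and $T_bT_{b'}^{-1}$.
\item Each of these three generators sends $\ba$ to a cut system disjoint from $\ba$.
\item The curve $e$ is disjoint from $E$ and meets each of $a'$ and $b'$ exactly once.
\end{enumerate}
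\end{lemma}

\noindent The precise construction of $P$ and the proof are given in Section \ref{sec:proof}. Combining (1) and (2) with Lemma \ref{lem:cut}, we obtain the following.

\begin{proposition}\label{prop:fibre}
The operator $\rho_\ba$ commutes with every element of the framed fibre $P$.
\end{proposition}

\section{Proof of the Main Theorem}\label{sec:main}

We keep the notation of the last section, and write mapping classes for their images in $\mathrm{GL}(V)$.

\begin{proposition}\label{prop:handle}
The operator $\rho=\rho_\ba$ commutes with $\Gamma_E$.
\end{proposition}
\noindent Proof. For $x\in\Gamma_E$, put
\[
c(x)=x^{-1}\rho x\rho^{-1}.
\]
There is a pants decomposition containing $\ba$ and $\partial E$. Hence $c(x)\in\overline{\Gamma}_E$ by Lemma \ref{lem:normal}.

First, $c(x)$ commutes with $P$. Indeed, let $y\in P$. Then $xyx^{-1}\in P$ by Lemma \ref{lem:top} (1), and using Proposition \ref{prop:fibre} twice, we have
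\[
(\rho x\rho^{-1})\,y\,(\rho x\rho^{-1})^{-1}=\rho\,(xyx^{-1})\,\rho^{-1}=xyx^{-1}.
\]
This says that $c(x)\,y\,c(x)^{-1}=y$.

Next, $c(x)$ is central in $\overline{\Gamma}_E$. Let $Z\subset\Gamma$ be the subgroup of elements commuting with $c(x)$. We have just seen that $P\subset Z$. Since $e$ is disjoint from $E$, the twist $T_e$ commutes with $\overline{\Gamma}_E$, so $T_e\in Z$. Let $(\gamma,\gamma')$ be either $(a_1,a')$ or $(b,b')$, and put $y=T_\gamma T_{\gamma'}^{-1}\in P$. The curve $e$ is disjoint from $\gamma$ and meets $\gamma'$ once, so the braid relation gives
\[
y^{-1}T_e\,y=T_{\gamma'}T_eT_{\gamma'}^{-1}=T_e^{-1}T_{\gamma'}T_e .
\]
Therefore $T_{\gamma'}\in Z$, and then $T_\gamma=yT_{\gamma'}\in Z$. Thus $Z$ contains $T_{a_1}$ and $T_b$, and hence all of $\Gamma_E$.

It follows that
\[
c(x_1x_2)=x_2^{-1}c(x_1)\,x_2\;c(x_2)=c(x_1)\,c(x_2),
\]
so $c$ is a homomorphism from $\Gamma_E$ to an abelian group. The twist $T_{a_1}$ fixes $\ba$, and so $c(T_{a_1})=1$ by Lemma \ref{lem:cut}. As $T_b$ is conjugate to $T_{a_1}$ in $\Gamma_E$, we also have $c(T_b)=1$. Hence $c$ is trivial. \qed

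\begin{theorem}\label{thm:variation}
Let $g\geq2$ and let $\V$ be a variation of symplectic type on $\cM_\Sigma$. Then the action of $K$ on $V$ is the same at all marked Ihara points, and it commutes with the monodromy.
\end{theorem}
\noindent Proof. Let $\ba$, $b$ and $E$ be as above. The element $f=T_{a_1}T_b\in\Gamma_E$ sends $\ba$ to $\ba'=\{b,a_2,\dots,a_g\}$. By \eqref{eq:equiv} and Proposition \ref{prop:handle},
\[
\rho_{\ba'}=f\rho_\ba f^{-1}=\rho_\ba .
\]
The numbering of $\ba$ and the curve $b$ were arbitrary, and any two cut systems are connected by a sequence of such replacements \cite{ht,wajnryb}. Hence $\rho_\ba$ is independent of $\ba$, and $\rho_\cP$ is independent of $\cP$. By \eqref{eq:equiv} again, it commutes with $\Gamma$. This holds for every $\K$ and $\kappa$. \qed

\begin{theorem}\label{thm:main}
Let $g\geq2$ and let $v,v'$ be Ihara points of $\cM_\Sigma$. Then $\cO(G_{v,v'})$, with its limit mixed Hodge structure, is the realisation of an ind-object of $\MTM$, unique up to a unique isomorphism compatible with the realisation. The ring structures and the groupoid operations are morphisms of motives.
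\end{theorem}
\noindent Proof. Choose markings of $v$ and $v'$. They identify the paths from $v$ to $v'$ with $\Gamma$. For any $\V$ of symplectic type, they also identify both limits with $V$, and by Theorem \ref{thm:variation} the element $\kappa$ acts on both by one operator $\rho$ commuting with $\Gamma$. Since $\mu$ is a morphism of mixed Hodge structures, we have
\[
\big(\kappa\cdot\mu(\xi\otimes u)\big)(\gamma)=\xi(\rho^{-1}\gamma\rho\,u)=\xi(\gamma u)=\mu(\xi\otimes u)(\gamma)
\]
for $\gamma\in\Gamma$. These paths are Zariski dense, so $\kappa$ fixes $\mu(\xi\otimes u)$. Such elements span $\cO(G_{v,v'})$. Hence $K$ acts trivially on this ring, which is thus a union of motivic Hodge structures. The remaining assertions follow from Theorem \ref{thm:hain} and the full faithfulness in Theorem \ref{thm:dg} (1). \qed

\begin{remark}
The hypothesis $g\geq2$ is needed to construct $P$ and $e$, and it cannot be dropped. The abelianisation of the pro-unipotent radical in genus $1$ involves the Hodge structures of all cusp forms for $\mathrm{SL}_2(\Z)$, which are not of Tate type.
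\end{remark}

\section{The Johnson Homomorphism and the Grothendieck--Teichm\"uller Group}\label{sec:johnson}

Let $\Sigma$ have genus $g\geq2$, one boundary component and no punctures. Denote by $\mathfrak{g}$ the Lie algebra of $G$, and by $\mathfrak{p}$ the Malcev Lie algebra of $\pi_1(\Sigma)$ based on the boundary. The action of $\Gamma$ induces the \textit{Johnson homomorphism} $\tau\colon\mathfrak{g}\to\Der\mathfrak{p}$. It is a morphism of pro-variations on $\cM_\Sigma$ \cite{hain97,hain20}.

\begin{theorem}\label{thm:johnson}
At any Ihara point, $\tau$ is the Hodge realisation of a morphism of pro-objects of $\MTM$.
\end{theorem}
\noindent Proof. Theorem \ref{thm:main} shows that $\mathfrak{g}$ is motivic. Let $\Sigma^+$ be $\Sigma$ with a puncture, and $\mathfrak{g}^+$ the Lie algebra of its relative completion. The fibre of the map forgetting the puncture gives a morphism of pro-variations $\mathfrak{p}\to\mathfrak{g}^+$ on $\cM_{\Sigma^+}$, where the surface group is now based at the puncture \cite{hain97}. It is injective, because $\mathfrak{p}$ has trivial centre and its image acts on $\mathfrak{p}$ by inner derivations.

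Given an Ihara point of $\cM_\Sigma$, let the puncture approach the labelled point along the tangent vector. This defines an Ihara point of $\cM_{\Sigma^+}$. The limit of $\mathfrak{p}$ there is the structure on $\mathfrak{p}$ based at the tangent vector. By Theorem \ref{thm:main} for $\Sigma^+$, it is a subobject of a motivic structure, and hence motivic. So is $\Der\mathfrak{p}$, and $\tau$ is a morphism of motives by Theorem \ref{thm:dg} (1). \qed\\

Let $\mathrm{GT}$ be Drinfeld's pro-algebraic Grothendieck--Teichm\"uller group over $\Q$. Brown \cite{brown} proved that the natural map $\pi_1(\MTM)\to\mathrm{GT}$ is injective. He also proved that the periods of $\MTM$ lie in $\mathcal{Z}[(2\pi i)^{-1}]$, where $\mathcal{Z}$ is the $\Q$-algebra of multiple zeta values. The Deligne--Drinfeld conjecture, proved in \cite{openai} (see also \cite{willwacher,es}), says that this map is an isomorphism. We use the conjecture only for (2) below.

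\begin{corollary}\label{cor:gt}
Let $\Sigma$ be any surface of genus $g\geq2$.
\begin{enumerate}[(1)]
\item The periods of $\cO(G_{v,v'})$ lie in $\mathcal{Z}[(2\pi i)^{-1}]$ for all Ihara points $v,v'$.
\item The group $\mathrm{GT}$ acts on the groupoid formed by the $G_{v,v'}$, and the Johnson homomorphism of Theorem \ref{thm:johnson} is equivariant.
\end{enumerate}
\end{corollary}
\noindent Proof. This follows from Theorems \ref{thm:main} and \ref{thm:johnson} and the results just quoted. \qed\\

Our argument identifies only the Hodge realisation. This leaves the following question.

\begin{problem}
Show that the $\ell$-adic realisation of the motive in Theorem \ref{thm:main} is $\cO(G_{v,v'})\otimes\Q_\ell$ with its natural Galois action.
\end{problem}

\section{The Case of Genus $1$}\label{sec:one}

In this section $X=\cM_{1,1}$ and $\Gamma=\mathrm{SL}_2(\Z)$. We use a cellular construction of the kind that is familiar from motivic fundamental groups; compare \cite{levine}.

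Let $\DM(-)$ be the presentable category of Voevodsky motives over a complex variety, and $\mathsf{D}(-)$ the ind-completion of the bounded derived category of mixed Hodge modules. By Tubach \cite{tubach}, there is a colimit-preserving monoidal realisation $\mathrm{R}\colon\DM(-)\to\mathsf{D}(-)$ which commutes with the six operations. Write $X$ as the quotient of the modular curve of level $3$ by $\mathrm{SL}_2(\Z/3)$, and take equivariant objects. With rational coefficients, invariants under a finite group form a direct summand. Hence $\mathrm{R}$ extends to $X$, and commutes with inverse and direct images along $\pi\colon X\to\mathrm{Spec}\,\C$ and along any point $x\colon\mathrm{Spec}\,\C\to X$.

\begin{theorem}\label{thm:genusone}
For any $x\in X(\C)$, there is an object of $\DM(\C)$ whose Hodge realisation is $\cO(G_{x,x})$.
\end{theorem}
\noindent Proof. Let $S_m\in\DM(X)$ be the $m$-th symmetric power of the motive $h^1$ of the universal elliptic curve. It is dualisable. Let $\mathcal{C}$ be the localising subcategory generated by the objects $S_m\otimes\pi^*N$, for $m\geq0$ and $N\in\DM(\C)$. The inclusion of $\mathcal{C}$ has a right adjoint, and we denote its value on $x_*\Q$ by $A$. By adjunction, the map $A\to x_*\Q$ is characterised up to isomorphism by two properties:
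\begin{enumerate}[(a)]
\item $A$ belongs to $\mathcal{C}$;
\item the induced map $\pi_*(S_m^\vee\otimes A)\to x^*S_m^\vee$ is an isomorphism for every $m$.
\end{enumerate}
The same definition and characterisation apply in $\mathsf{D}(X)$, and $\mathrm{R}$ preserves both properties. It therefore suffices to verify them for the ind-variation $\mathbb{O}$ with fibres $\cO(G_{x,y})$, mapping to $x_*\Q$ by evaluation at the constant path. We then have $\mathrm{R}(A)\cong\mathbb{O}$, and $x^*A$ is the required motive.

By the theorem of the fixed part, each weight-graded piece of a variation of symplectic type is a sum of tensor products of some $\mathrm{R}(S_m)$ with a constant Hodge structure. This gives (a).

Property (b) can be checked on the underlying complexes of vector spaces. So let $V$ be a representation of $G$, and consider $H^i(\Gamma;V\otimes\cO(G))$. For $i=0$, evaluation identifies it with $V$, since $\Gamma$ is Zariski dense. Representations of symplectic type are closed under extensions, and $\Gamma$ is finitely generated. Hence for $i=1$ it equals $H^1(G;V\otimes\cO(G))$, which is zero. For $i\geq2$ it vanishes because $\Gamma$ is virtually free. This proves (b). \qed

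\begin{remark}
The last step depends on $\Gamma$ having virtual cohomological dimension one. For $g\geq2$, the same construction would require the truncation of a motive, which is not available in $\DM$.
\end{remark}

\section{Proof of Lemma \ref{lem:top}}\label{sec:proof}

Remove $E$ from $\Sigma$ and cut along $a_2,\dots,a_g$. The result is a connected planar surface, with two boundary components $a_2^+$ and $a_2^-$ coming from $a_2$. Join $a_2^+$ to $a_2^-$ by a simple arc, chosen so that it closes up to a curve $e$ on $\Sigma$. The complement of this arc is still connected, so we can choose a simple arc $\varepsilon$ from $\partial E$ to $a_2^+$ which avoids $e$.

Let $S$ be a thin regular neighbourhood of $E\cup\varepsilon\cup a_2^+$, taken on the $+$ side of $a_2$. It is a torus with two boundary components, one of which is $a_2^+$. Capping $a_2^+$ with a disc gives a surface $\bar E\cong E$. The framed Birman exact sequence \cite[Section 4.2]{fm} reads
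\[
1\to\pi_1(U\bar E)\to\Gamma_S\to\Gamma_{\bar E}\to1,
\]
where $U\bar E$ is the unit tangent bundle. We define $P$ as the image of $\pi_1(U\bar E)$ under $\Gamma_S\to\Gamma$.\\

\noindent(1) Since $E\subset S$ and $\pi_1(U\bar E)$ is normal in $\Gamma_S$, the group $\Gamma_E$ normalises $P$.

The complement of $a_1\cup b$ in $E$ is a collar of $\partial E$. Prolong $\varepsilon$ through this collar to the point $a_1\cap b$. Dragging $a_1$ and $b$ along the prolonged arc gives simple loops $\alpha$ and $\beta$ based at the centre of the disc, and they generate $\pi_1(\bar E)$. Let $a'$ and $b'$ be the band sums of $a_1$ and $b$ with $a_2^+$ along the same arc.

A thin annulus around $\alpha$, enlarged to contain the disc, is bounded by $a_1$ and $a'$. Likewise, such an annulus around $\beta$ is bounded by $b$ and $b'$. The group $\pi_1(U\bar E)$ is generated by the fibre circle and by lifts of $\alpha$ and $\beta$. By the formula for pushing a disc \cite[Section 4.2]{fm}, these map to $T_{a_2}$, $T_{a_1}T_{a'}^{-1}$ and $T_bT_{b'}^{-1}$, up to inverses and powers of $T_{a_2}$.\\

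\noindent(2) All three generators are supported on $S$, so they fix $a_2,\dots,a_g$. The curves $a_2$, $a_1$ and $a'$ are disjoint from $a_1$, so the first two generators fix $a_1$ as well.

The third generator pushes the disc once around $\beta$, which crosses $a_1$ exactly once. This replaces $a_1$ with its band sum with $a_2^+$ along a subarc of $\beta$ that joins the crossing to the base point. The interior of this subarc avoids $a_1$, so the new curve is disjoint from $a_1$. It lies in $S$, so it is also disjoint from $a_2,\dots,a_g$.\\

\noindent(3) The curve $e$ is disjoint from $E$ and $\varepsilon$ by construction. It meets $S$ in a single arc, which crosses the collar of $a_2^+$ away from $\varepsilon$. Each of $a'$ and $b'$ runs once around that collar, and so meets $e$ exactly once. \qed

\end{document}
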